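\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\md}{\mathrm d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Blowup of the second kind]{On self-similar blowup of the second kind for the aggregation equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the first singularity of radially decreasing solutions to $u_t+\Div(uv)=0$, $v=-\nabla K*u$, where $\nabla K(x)=x|x|^{\alpha-2}$ and $\alpha\in(2-d,2)$. Computations of Huang and Bertozzi predict that it is self-similar, with an anomalous exponent. For every $d$ and $\alpha$, we prove that there is exactly one similarity solution with a bounded decreasing profile, up to scaling, and that it is smooth and of the second kind. We also prove that no mass concentrates at the first blowup time. When $\alpha\le4-d$, which includes $K=|x|$ in 2D and 3D, every smooth radially decreasing solution of finite mass converges to this similarity solution in relative error at a power rate. Some restriction on $\alpha$ is necessary: for certain $\alpha$ in high dimensions, the blowup from Gaussian data is not asymptotically self-similar.
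\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of singularities in the aggregation equation
\begin{equation}\label{Agg}
u_t+\Div(uv)=0,\quad v=-\nabla K*u,\quad u(0,\cdot)=u_0\ge0
\end{equation}
in $\bR^d$, where $\nabla K(x)=x|x|^{\alpha-2}$ and $\alpha\in(2-d,2)$. The equation describes a density $u$ of particles that attract each other in pairs, and is used to model swarms and granular media. The most studied kernel is $K=|x|$. Throughout the paper we write
$$
s=d+\alpha-2,\qquad \kappa=2-\alpha,
$$
so that $s,\kappa>0$, $s+\kappa=d$, and $\Delta K=s|x|^{-\kappa}$.

Smooth solutions blow up in finite time for such kernels; see Bertozzi, Carrillo, and Laurent \cite{BCL}. The local theory in $L^p$, with critical exponent $p=d/s$, was developed by Bertozzi, Laurent, and Rosado \cite{BLR}, Dong \cite{Don10}, and Bertozzi, Garnett, and Laurent \cite{BGL}. Solutions can be continued as measures when $\alpha\ge1$ by Carrillo et al.\ \cite{CDFLS}, and for all $\alpha$ in the radially decreasing class by \cite{BGL}.

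These results do not say what the first singularity looks like. The natural candidates are the similarity solutions
\begin{equation}\label{ss}
u(t,x)=(T-t)^{-1-s\beta}\,U\Big(\frac{x}{(T-t)^\beta}\Big).
\end{equation}
The scaling of the equation leaves $\beta$ free. Solutions of the first kind conserve mass and have $\beta=1/\kappa$. Following \cite{BCL,Don10}, Dong \cite{Don11} showed that for $d\ge3$ and $\alpha\ge4-d$ the radial ones consist of a delta ring and a point mass, so none has a bounded profile. Huang and Bertozzi \cite{HB,HB2} found numerically that smooth radial solutions approach instead a solution of the \emph{second kind}. Its exponent $\beta$ is not given by a conservation law, its profile is decreasing with a power tail, and no mass concentrates at time $T$. For $K=|x|$ in odd dimensions, Huang, Witelski, and Bertozzi \cite{HWB} computed $\beta$ from a system of ordinary differential equations. As far as we know, the existence, the uniqueness, and the attractivity of such a profile have not been proved for any $\alpha\in(2-d,2)$.

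Our objective is to establish this picture. For all $d\ge1$ and $\alpha\in(2-d,2)$, we show that there is exactly one $\beta$ for which \eqref{ss} has a bounded decreasing profile, that the profile is unique up to scaling, and that $\beta>1/\kappa$; see Theorem \ref{thm2}. In the same range, we determine the blowup rate of $\nabla v$ and exclude mass concentration at time $T$; see Theorem \ref{thm3}. Our main result is Theorem \ref{thm4}: when $\alpha\le4-d$, every $C^2$ radially decreasing solution of finite mass satisfies
$$
u(t,x)=u_*(t,x)\big(1+O((T-t+|x|)^\eta)\big)
$$
for some $\eta>0$ and some similarity solution $u_*$. In particular, $u(T,x)\sim c|x|^{-s-1/\beta}$ near the origin. This covers all the kernels in 1D and 2D, and $K=|x|$ in 3D. The data need not be close to the profile, and their maximum may be degenerate. This is in contrast with the Newtonian case $\alpha=2-d$, where a flat core collapses to a point mass; cf.\ \cite{BGL,Don11}. Finally, Example \ref{ex5} shows that the prediction is false in some cases: if $d$ is large and $\alpha=2-d+\sqrt d$, the rescaled solution with Gaussian data oscillates up to the blowup time.

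The proofs rest on a sign property of the kernel that maps the mass function to the velocity. For all $\alpha$ it gives a comparison principle for the logarithmic derivative of the velocity, and uniqueness follows by the sliding method of Berestycki and Nirenberg \cite{BN}. Existence comes from Schauder's theorem on a set of monotone functions, a strategy used for one-dimensional fluid models by Huang, Qin, Wang, and Wei \cite{HQWW}. The main new idea is in the proof of convergence. We find a scale-invariant quantity $\Theta$, computed from the solution at a single time, which is constant exactly for similarity solutions. When $\alpha\le4-d$, it obeys a transport equation with a \emph{nonnegative} jump kernel. Its oscillation then decays by a coupling argument modeled on the proof of Harris' ergodic theorem by Hairer and Mattingly \cite{HM}. No spectral or numerical information about the profile is needed.

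We do not claim that $4-d$ is the exact threshold for convergence. In particular, for $K=|x|$ and $d\ge4$, Theorems \ref{thm2} and \ref{thm3} apply, but convergence remains open. We also do not treat nonradial or nonmonotone data.

\section{Characterization of second-kind similarity solutions}

\begin{definition}
A function $u\ge0$ on $\bR^d$ is \emph{admissible} if it is bounded, radially nonincreasing, and $0<\int|x|^{-\kappa}u\,\md x<\infty$. We set $u(0)=\lim_{x\to0}u(x)$. Its velocity is
$$
v(x)=-\int\big(\nabla K(x-z)+\nabla K(z)\big)u(z)\,\md z.
$$
\end{definition}

The added term is odd, so $v=-\nabla K*u$ whenever the latter converges absolutely.

\begin{theorem}[Existence and uniqueness of the profile]\label{thm2}
Let $d\ge1$ and $\alpha\in(2-d,2)$. There is exactly one $\beta\in\bR$ for which \eqref{Agg} has a weak solution of the form \eqref{ss} with $U$ admissible. The profile is unique up to $U\mapsto\lambda^sU(\lambda\,\cdot)$, $\lambda>0$, and it is smooth and positive. Moreover, $\beta>1/\kappa$, and for some $c,\delta>0$,
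\begin{equation}\label{tail}
U(x)=c|x|^{-\gamma}\big(1+O(|x|^{-\delta})\big)\ \text{ as }|x|\to\infty,\qquad \gamma:=s+\frac1\beta\in(s,d).
\end{equation}
\end{theorem}

Before the proof we fix some notation. We regard radial functions as functions of $r=|x|$ or of $y=\log r$. \emph{A derivative denoted by a prime is always taken in $y$.} For admissible $u$, write
$$
v=-ax,\qquad h=-\Div v=s|x|^{-\kappa}*u,\qquad M(r)=\int_{|x|<r}u\,\md x .
$$
Then $da(r)$ is the mean of $h$ over $\{|x|<r\}$, and $h=da+a'$. Let $a_0$ be the value of $a$ at the origin, let $\omega_d$ be the area of the unit sphere, and put
$$
A=\frac a{a_0},\qquad g=-\frac{a'}a,\qquad n=r^{-\kappa}M,\qquad P=\frac M{M'}=\frac{M}{\omega_dr^du}\in\Big[\frac1d,\infty\Big].
$$
Since $a_0=\frac sd\int r^{-\kappa}\,\md M$, the formula $\md\mu=\frac s{da_0}r^{-\kappa}\,\md M$ defines a probability measure on $(0,\infty)$. We set
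$$
\Pi(r)=\mu((0,r]),\qquad \bar A=\int A\,\md\mu .
$$

Let $\cG(r)$ be the mean of $|re_1-z|^{-\kappa-2}$ over the unit sphere of $\bR^{d+2}$, and define
$$
k_0=\frac{s\kappa}d,\qquad k(y)=k_0\,\cG(e^y),\qquad \psi(r)=\kappa\int_0^1\cG(rt)\,t^{\kappa-1}\,\md t .
$$

\begin{lemma}\label{lemk}
i) For admissible $u$, with convolution in the variable $y$,
\begin{equation}\label{conv}
a=k*n,\qquad a_0=k_0\int n\,\md y,\qquad A(r)=\int\psi(r/\rho)\,\md\mu(\rho).
\end{equation}

ii) We have $k(y)=e^{-(\kappa+2)y}k(-y)>0$. As $y\to-\infty$, $k\to k_0$ and $e^{-2y}k'$ has a finite limit $k_1$. For some $\nu\in(0,1)$, $k+|yk'|\le C|y|^{-\nu}$ when $0<|y|\le1$.

iii) If $s\le2$, then $k'\ge0$ for $y<0$ and $k'\le-(\kappa+2)k$ for $y>0$. If $s>2$, then $\log k$ is finite and concave on $\bR$.
\end{lemma}

\begin{proof}
Let $\bar K(r,\rho)$ be the mean of $K$ over the sphere $|x-re_1|=\rho$. Then $\omega_d\rho^{d-1}\partial_\rho\bar K$ is the integral of $\Delta K$ over the enclosed ball. For $r\ne\rho$ we differentiate in $r$ and integrate by parts in the polar angle:
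\begin{equation}\label{mixed}
\partial_r\partial_\rho\bar K=-\frac s{\omega_d}\int_{|z|=1}\frac{z_1\,\md S(z)}{|re_1-\rho z|^{\kappa}}=-k_0\,r\rho^{-\kappa-1}\cG(r/\rho).
\end{equation}
This is the computation in \cite[Lemma 4.4]{Don10}; for $d=1$ both sides are elementary. A unit mass spread over $|x|=\rho$ contributes $r^{-1}\partial_r\bar K$ to $a(r)$. This contribution is continuous in $\rho$ and vanishes as $\rho\to\infty$. By \eqref{mixed}, it equals
$$
k_0\int_\rho^\infty\cG(r/t)\,t^{-\kappa-1}\,\md t=\frac sd\,\rho^{-\kappa}\psi(r/\rho).
$$
Integration against $\md M(\rho)$ gives i).

For ii), note that $\cG(r)=r^{-\kappa-2}\cG(1/r)$ and that $\cG$ is smooth and even near $0$. Near $r=1$, both $\cG$ and $|r-1||\partial_r\cG|$ are bounded by $C\int_0^\pi(|r-1|+\theta)^{s-2}\,\md\theta$.

For $r<1$ we have the classical formula $\cG(r)={}_2F_1(1+\frac\kappa2,1-\frac s2;1+\frac d2;r^2)$. Euler's integral gives
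\begin{equation}\label{euler}
\cG(r)=c\int_0^{\min(1,r^{-2})}t^{\kappa/2}(1-t)^{s/2-1}(1-r^2t)^{s/2-1}\,\md t .
\end{equation}
This extends to $r>1$, since both sides transform in the same way under $r\mapsto1/r$. If $s\le2$, then $\cG$ is nondecreasing on $(0,1)$, and the symmetry in ii) gives the claim for $y>0$. If $s>2$, substitute $t=e^{2z}$. The integrand becomes log-concave in $(y,z)$, and marginals of log-concave functions are log-concave \cite{Pr}.
\end{proof}

\begin{lemma}\label{lemA}
For admissible $u$, the function $h$ is radially decreasing, $a$ is $C^1$ in $y$ and vanishes at infinity, and $0<g\le\kappa$. With $\eta_0=\min(s/2,2/s)$ and constants depending only on $d$ and $\alpha$,
\begin{gather}
|a'(y+z)|\le C\max(e^{2z},e^{-\kappa z})\,|a'(y)|,\label{harn}\\
|a'|\ge c\,(d-1/P)\,n,\label{low}\\
c\,\Pi^{1/\eta_0}\le1-A\le1-\frac h{da_0}\le C\,\Pi^{\eta_0}.\label{API}
\end{gather}
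\end{lemma}

\begin{proof}
For $u=I_{|x|<1}$, \eqref{mixed} gives $h'=-\omega_dr^2k<0$, and $h\sim cr^{-\kappa}$ at infinity. Hence $-a'=da-h\asymp\min(r^2,r^{-\kappa})$. A general $u$ is a constant multiple of $\int\rho^{-s}I_{|x|<\rho}\,\md\sigma(\rho)$ for a probability measure $\sigma$. Therefore
$$
-A'\asymp\int\min\big((r/\rho)^2,(\rho/r)^\kappa\big)\,\md\sigma(\rho).
$$
This gives \eqref{harn}. It also gives \eqref{low}, because $(d-1/P)n/a_0$ is a constant multiple of $\int_{\rho<r}(\rho/r)^\kappa\,\md\sigma$ for a.e.\ $r$. The bound $g\le\kappa$ follows from $a'+\kappa a=k*(r^{-\kappa}M')\ge0$. Finally, let $X=\min(r/\rho,1)$. Then $\Pi=\int X^s\,\md\sigma$, while the two middle terms of \eqref{API} are comparable to $\int X^2\,\md\sigma$. So \eqref{API} follows from $h\le da$ and Jensen's inequality.
\end{proof}

We now come to the sign property. For admissible $u$, let
$$
J(y,z)=k'(y-z)+g(y)\,k(y-z).
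$$
If $f$ is locally Lipschitz with $f,f'\in L^1(\bR)$, then $k*f$ is $C^1$ with derivative $k*f'$. By Lemma \ref{lemk} ii) and integration by parts,
\begin{equation}\label{Jf}
a(y)\Big(\frac{k*f}a\Big)'(y)=\int J(y,z)f(z)\,\md z\qquad\text{if $f(y)=0$ or $s>2$.}
\end{equation}
Moreover, for each $y$ there is $z_*(y)\in\bR$ such that
\begin{equation}\label{sign}
(z-z_*(y))\,J(y,z)\ge0\ \text{ for a.e.\ }z,\qquad\text{and }z_*(y)=y\ \text{ if }s\le2 .
\end{equation}
For $s\le2$ this follows from Lemma \ref{lemk} iii) and $0<g\le\kappa$. For $s>2$, the ratio $J(y,z)/k(y-z)$ is nondecreasing in $z$, with limits $g(y)-\kappa-2<0$ and $g(y)>0$.

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: the profile equation.} For radial solutions, \eqref{Agg} is equivalent to $M_t=aM'$. For \eqref{ss} this reads
$$
(\beta-a)M'=bM,\qquad b:=\kappa\beta-1,
$$
where $a$ and $M$ now belong to $U$. Since $a$ is strictly decreasing, $b=0$ would force $M'=0$ a.e. Thus $b\ne0$, $U>0$, and $P=(\beta-a)/b$. Since $P\ge1/d$, with equality in the limit $r\to0$, we get $b>0$. With $\zeta=\beta/b$,
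\begin{equation}\label{prof}
P=\frac1d+\Big(\zeta-\frac1d\Big)(1-A).
\end{equation}
This equation is invariant under dilations and under multiplication of $U$ by constants.

Conversely, let an admissible $U$ satisfy \eqref{prof} for some $\zeta\in\bR$. By \eqref{conv}, $\int P\,\md\mu=1/\kappa$. Since $0<\bar A<1$, \eqref{prof} implies $\zeta>1/\kappa$. We obtain a solution \eqref{ss} by taking $b$, $\beta$, and the multiple of $U$ for which
\begin{equation}\label{par}
b=\frac1{\kappa\zeta-1},\qquad\beta=\zeta b,\qquad a_0=b\Big(\zeta-\frac1d\Big).
\end{equation}
It therefore suffices to study \eqref{prof}.

\emph{Step 2: regularity and decay.} For a solution of \eqref{prof} we have
$$
a(x)=\int_0^1h(tx)\,t^{d-1}\,\md t,\qquad U(x)=\frac{U(0)}{dP(x)}\exp\int_0^1\Big(\frac1{P(tx)}-d\Big)\frac{\md t}t .
$$
So $a$, $P$, and $U$ inherit the local H\"older regularity of $h$, of any order. Since $h$ is a Riesz potential of $U$ of order $s>0$, a bootstrap gives $U\in C^\infty$. By \eqref{harn}, $e^{-2y}g$ has a positive limit as $y\to-\infty$.

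As $y\to\infty$, $n'/n=1/P-\kappa\to1/\zeta-\kappa=-1/\beta$. Hence $n$, $a=k*n$, and $P-\zeta$ decay exponentially. It follows that $n=ce^{-y/\beta}(1+O(e^{-\delta y}))$ and $a\asymp e^{-y/\beta}$. Since $U=n/(\omega_dr^sP)$, we get \eqref{tail}.

\emph{Step 3: uniqueness.} Let $U_1,U_2$ solve \eqref{prof} with $\zeta_1\ge\zeta_2$, and put $\Gamma_i=-\log A_i$. These functions are increasing. By Step 2, $\Gamma_i\sim c_ie^{2y}$ at $-\infty$ and $\Gamma_i=(\kappa-1/\zeta_i)y+O(1)$ at $+\infty$. Thus there is a smallest $y_0\in\bR$ with $\Gamma_1(\cdot+y_0)\ge\Gamma_2$. After dilating $U_1$, we may assume $y_0=0$. Then $P_1\ge P_2$ by \eqref{prof}, so $R=M_1/M_2$ is nonincreasing. It is also bounded.

We apply \eqref{Jf} for $U_2$ to $f=n_1-R(z_*(y))n_2$. By \eqref{sign},
$$
a_1(g_1-g_2)(y)=\int|J_2(y,z)|\,\big|R(z)-R(z_*(y))\big|\,n_2(z)\,\md z\ge0 .
$$
As $y\to-\infty$, $e^{-2y}J_2(y,z)\to k_1e^{-2z}+c$ with $c>0$, and this limit vanishes for at most one $z$. Suppose $R$ is not constant. Fatou's lemma, applied along sequences on which $R(z_*(y))$ converges, gives $\liminf_{y\to-\infty}e^{-2y}(g_1-g_2)>0$. Hence
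$$
\Gamma_1-\Gamma_2\ge c\min(e^{2y},1).
$$
Since $\Gamma_1'=g_1\le C\min(e^{2y},1)$, this contradicts the minimality of $y_0$. So $U_1$ is a multiple of $U_2$, and $\zeta_1=\zeta_2$.

\emph{Step 4: existence.} For $L>1$, consider the nonincreasing functions $\vartheta:[-L,L]\to[0,d]$. They form a compact convex subset of $L^1$. Extend $\vartheta$ by $d$ to the left and by $0$ to the right. Then $M=\exp\int_0^y\vartheta$ is the mass function of the admissible density $\vartheta M/(\omega_dr^d)$. Define
$$
\hat P=\frac1d+\frac{a_0-a}\Lambda,
$$
where $\Lambda>0$ is chosen so that $\hat P=1/\kappa$ at $y=0$. The map $\vartheta\mapsto1/\hat P$ preserves our set, and it is continuous by \eqref{conv}. By Schauder's theorem it has a fixed point. For this fixed point, $P=\hat P$ on $[-L,L]$, and $\log n$ is concave, with maximum value $0$ at $y=0$.

We derive bounds independent of $L$. By Lemma \ref{lemk},
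\begin{equation}\label{a0a}
a_0-a(y)\le C\int\min(1,e^{2(y-z)})\,n(z)\,\md z .
\end{equation}
Define $Y>0$ by $n(-Y)=1/2$. By concavity, $\int_{-\infty}^0n\le CY$, so $\Lambda\le C(1+Y)$. Concavity also gives $0\le\vartheta-\kappa\le2/Y$ on $[-Y/2,0]$. If $Y\ge4/s$, then $d-\vartheta\ge s/2$ on this interval. So the interval lies in $[-L,0]$, and on it $P'\ge c/\Lambda$ by \eqref{low}. Thus
$$
\frac{cY}{1+Y}\le\frac1\kappa-P(-Y/2)\le\frac2{\kappa^2Y}.
$$
We conclude that $Y\le C$ and $\Lambda\le C$.

By \eqref{low} at $y=0$ and \eqref{harn}, $|a'|\ge c$ on $[-1,1]$. Therefore $\Lambda\ge c$, and $P\ge1/\kappa+c$ at $y=1$. Concavity now yields $n\le Ce^{-c|y|}$. Consequently $a_0\le C$, and on $[-L,L]$ we have $0\le P'\le\kappa a_0/\Lambda\le C$ and, by \eqref{a0a}, $P-1/d\le C\min(e^{cy},1)$. The last estimate bounds the densities uniformly. Along a sequence $L\to\infty$, they converge to an admissible solution of \eqref{prof}. The theorem is proved.
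\end{proof}

\section{The blowup rate and absence of mass concentration}

From now on we assume that
\begin{equation}\label{data}
u_0\text{ is admissible},\qquad u_0\in L^1\cap C^2,\qquad \nabla u_0,\ \nabla^2u_0\in L^\infty .
\end{equation}
Constants may depend on $u_0$, but not on time.

We recall the standard local theory. Iterate the map that transports $u_0$ by the velocity of the previous iterate. Along particle paths the density equals $u_0\exp\int h\,\md t$, so the iterates are admissible; cf.\ \cite{BGL}. They are bounded in $C^2$ for a short time, because
$$
\|\nabla^{j+1}v\|_\infty\le C(\|\nabla^ju\|_\infty+\|u\|_1),\qquad j=0,1,2.
$$
By $M_t=aM'$, $M'\le dM$, and \eqref{conv}, the iteration contracts in the norm $\sup|M|/\min(r^d,1)$. This gives a unique solution in the class \eqref{data} on a maximal interval $[0,T)$. Since $\|\nabla v\|_\infty\asymp a_0$, Gronwall's inequality shows that the solution continues as long as
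$$
\tau=\int_0^ta_0\,\md t
$$
stays finite.

\begin{theorem}\label{thm3}
Let $d\ge1$, $\alpha\in(2-d,2)$, and assume \eqref{data}. Then $T<\infty$ and
$$
c\le(T-t)\|\nabla v(t)\|_\infty\le C,\qquad u(t,x)\le C|x|^{-\gamma_0}
$$
on $[0,T)$, for some $\gamma_0=\gamma_0(d,\alpha)<d$. In particular, $u$ stays bounded in $L^p$ for $1\le p<d/\gamma_0$, and no mass concentrates at time $T$.
\end{theorem}

We measure the size of the core by the length $\ell(t)$, and rescale as follows:
$$
a_0=\frac{\omega_d}d\,u(t,0)\,\ell^s,\qquad \xi=\log\frac r\ell,\qquad\tilde u=\frac u{u(t,0)} .
$$
Then $\md\mu=s\,\tilde u\,e^{s\xi}\,\md\xi$. Let $D=\partial_\tau-A\,\partial_y$ be the derivative along particle paths, and let $B=-\md\log\ell/\md\tau$.

\begin{lemma}\label{lemrep}
With constants depending only on $d$ and $\alpha$,
\begin{gather}
\frac{\md\log a_0}{\md\tau}=\kappa\bar A,\qquad B=1+\frac\kappa s(1-\bar A),\qquad c\le\bar A\le1-c,\label{rates}\\
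D\Pi=\kappa\int_{(0,r]}(A-\bar A)\,\md\mu\ge c\,\Pi(1-\Pi).\label{rep}
\end{gather}
In particular, $c\le D\xi=B-A\le C$.
\end{lemma}

\begin{proof}
The measure $\md M$ is transported, $D\log r^{-\kappa}=\kappa A$, and $u(t,0)=u_0(0)e^{d\tau}$. This gives the three identities. Under $\mu$, the variable $\Pi$ is uniformly distributed on $[0,1]$. By \eqref{API}, there are $c_1\in(0,1)$ and two sets of measure at least $c$ on which $A\ge1-c_1/2$ and $A\le1-c_1$, respectively. Hence $c\le\bar A\le1-c$ and $\int|A-\bar A|\,\md\mu\ge c$. Since $A$ is decreasing, the integral in \eqref{rep} is a concave function of $\Pi$. It vanishes at $0$ and $1$, and its maximum is $\frac12\int|A-\bar A|\,\md\mu$. This proves \eqref{rep}.
\end{proof}

\begin{lemma}\label{lemcomp}
There is $\delta>0$ such that
\begin{equation}\label{comp}
\frac n{a_0}+\tilde u\,e^{s\xi}\le Ce^{-2\delta|\xi|},\qquad A\le Ce^{-2\delta\xi},\qquad|A'|\ge c\min(e^{2\xi},e^{-\kappa\xi}).
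\end{equation}
For each $\xi_1$, we have $\tilde u\ge c(\xi_1)>0$ on $\{\xi\le\xi_1\}$ for all large $\tau$. Finally, once a particle is at $\xi=\xi_1\ge0$,
\begin{equation}\label{freeze}
\text{its values of $\log r$ and $\log u$ change by at most }Ce^{-2\delta\xi_1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{API},
$$
0\le-D\log\tilde u=d-h/a_0\le\min(d,C\Pi^{\eta_0}).
$$
A particle with $\Pi\le1/2$ started in $\{\Pi\le1/2\}$, where $u_0\ge c$. By \eqref{rep}, $\int\Pi^{\eta_0}\,\md\tau\le C$ along its past. Hence $\tilde u\ge c$ on $\{\Pi\le1/2\}$. Since $\Pi\le e^{s\xi}$ and $D\xi\ge c$, a particle with $\xi\le\xi_1$ was in this set a bounded time earlier, if $\tau$ is large. This proves the lower bound for $\tilde u$.

It also follows that $\Pi\ge1/2$ for $\xi\ge C$. In that region, $(1-\Pi)e^{2\delta\xi}$ is nonincreasing along particle paths if $\delta$ is small, by \eqref{rep}. We take $2\delta<\min(s,\kappa)$. At $t=0$ we have $1-\Pi\le Cr^{-\kappa}$. Therefore $1-\Pi\le Ce^{-2\delta\xi}$ at all times. Since $\tilde u\le1$ is nonincreasing, $\tilde ue^{s\xi}\le Ce^{-2\delta|\xi|}$. The bounds for $n$ and $A$ follow from \eqref{conv} and
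$$
\frac{n}{a_0}=d\int_{-\infty}^\xi e^{-\kappa(\xi-z)}\,\tilde u(z)\,e^{sz}\,\md z.
$$
By \eqref{API}, $A\ge1-Ce^{s\eta_0\xi}$. So $A$ drops by at least $1/2$ on a fixed interval of $\xi$, and \eqref{harn} gives the lower bound for $|A'|$. Finally, $D\log r=-A$, $0\le D\log u\le dA$, and $D\xi\ge c$ imply \eqref{freeze}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{rates}, $\frac{\md}{\md t}(1/a_0)=-\kappa\bar A\in[-\kappa,-c]$. Thus $T<\infty$. As $t\to T$ we have $\tau\to\infty$, hence $a_0\to\infty$ and $a_0\asymp1/(T-t)$.

Choose $\gamma_0<d$ such that $B\ge d/\gamma_0$. Then $u(t,0)\ell^{\gamma_0}$ is nonincreasing, so $ur^{\gamma_0}\le C$ for $\xi\le0$. The same bound holds at $t=0$, since $u_0\le C\min(1,r^{-d})$. A particle with $\xi>0$ can be traced back until $\xi=0$ or $t=0$, and \eqref{freeze} finishes the proof.
\end{proof}

\section{The case $d+\alpha\in(2,4]$}

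In this section we show that the profile of Theorem \ref{thm2} describes every blowup in the class \eqref{data} when $s\le2$.

\begin{theorem}[Convergence to the similarity solution]\label{thm4}
Let $d\ge1$, $\alpha\in(2-d,2)$, and $\alpha\le4-d$. Assume \eqref{data}, and let $\beta$, $U$, and $\gamma$ be as in Theorem \ref{thm2}. Then there are $\lambda,\eta,C>0$ such that
$$
\Big|\frac{u(t,x)}{u_*(t,x)}-1\Big|\le C(T-t+|x|)^\eta\quad\text{on }[0,T)\times\bR^d,
$$
where
$$
u_*(t,x)=\frac{\lambda^s}{(T-t)^{1+s\beta}}\,U\Big(\frac{\lambda x}{(T-t)^\beta}\Big).
$$
In particular, $u(T,x)=c_*|x|^{-\gamma}(1+O(|x|^\eta))$ as $x\to0$, with $c_*>0$. For $p\ge1$, $u(T)\in L^p$ if and only if $p<d/\gamma$.
\end{theorem}

The profile equation \eqref{prof} says that $P/a$ is an affine function of $1/a$ with slope $\zeta$. We shall follow this slope along a general solution. Since $P$ is infinite where $u$ vanishes, we need a cutoff. Let $m$ be the total mass, and let $\chi=\chi(M)\in[0,1]$ be a smooth function of $M$, equal to $1$ for $M\le m/3$ and to $0$ for $M\ge m/2$. By Theorem \ref{thm3}, there is $r_1>0$ such that $\chi=1$ for $r\le r_1$ and all $t<T$. Define
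$$
w=\frac1a,\qquad Z=\frac{\chi P}a=\frac{\chi M}{M_t},\qquad\Theta=\frac{Z'}{w'}=\chi P+\frac{(\chi P)'}g .
$$
The function $\Theta$ is bounded on compact subintervals of $[0,T)$. Indeed, on $\{M\le m/2\}$ the density is $C^2$ and bounded below, so $|(\chi P)'|\le Cr^2$, while $g\ge cr^2$ by \eqref{comp}.

Let $W=1+e^{\delta\xi}$, with $\delta$ from Lemma \ref{lemcomp}. The following lemma is the key to the proof.

\begin{lemma}\label{lemkey}
Let $s\le2$. There is a time-dependent kernel $Q\ge0$ such that
\begin{equation}\label{eqTh}
D\Theta(y)=\int Q(y,z)\big(\Theta(z)-\Theta(y)\big)\,\md z+f(y),
\end{equation}
and the following hold.

i) $\int Q(y,z)\,\md z+\int_y^\infty Q(y,z)W(z)\,\md z\le C$.

ii) For each $\xi_0$ there is $q>0$ such that, for large $\tau$, $Q(y,z)\ge q$ whenever $\xi(y)\le\xi_0<\xi(z)<\xi_0+1$.

iii) $|f|\le Ce^{-c\tau}W$.
\end{lemma}

\begin{proof}
Write $D_t=a_0D=\partial_t-a\partial_y$. We have $a_t=k*n_t$ and
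$$
0\le n_t=a(n'+\kappa n)=\omega_d\,a\,r^su\le d\,a\,n .
$$
Define
$$
\cL\varphi(y)=\frac1{a(y)}\int k(y-z)\,n_t(z)\big(\varphi(z)-\varphi(y)\big)\,\md z .
$$
Since $k*(n_tw)=a'+\kappa a$, we get $\cL w=a'/a+\kappa-a_t/a^2$. Next, $n_tZ=\chi n$, so
$$
\cL Z=1-\hat aw-Za_t/a,\qquad\text{where }\hat n=(1-\chi)n,\quad\hat a=k*\hat n .
$$
From $D_tM=0$ and $D_tM_t=a_tM'=(a_t/a)M_t$, we find $D_tZ=-Za_t/a$. Altogether,
\begin{equation}\label{wZ}
D_tw=\cL w-\kappa,\qquad D_tZ=\cL Z-1+\hat aw .
\end{equation}

Let $\varphi$ be $w$ or $Z$. The function $n_t(\varphi-\varphi(y))$ is $C^1$ and vanishes at $y$. It is integrable together with its derivative, because $u$ is monotone. Thus \eqref{Jf}, \eqref{sign}, and Fubini's theorem give
$$
(\cL\varphi)'+\frac{a_t}a\varphi'=\frac1a\int J(y,z)\,n_t(z)\big(\varphi(z)-\varphi(y)\big)\,\md z=\frac1a\int H(y,z)\,\varphi'(z)\,\md z,
$$
where
$$
H(y,z)=\int_z^\infty|J(y,\cdot)|\,n_t\ \ \text{if }z>y,\qquad H(y,z)=\int_{-\infty}^z|J(y,\cdot)|\,n_t\ \ \text{if }z<y .
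$$
Here we used that $J(y,\cdot)$ changes sign exactly at $y$. The right-hand sides of \eqref{wZ} are $C^1$ in $y$, so we may differentiate these equations. We see that $w'$ and $Z'$ solve the same linear equation, except for the source $(\hat aw)'$. Since $aw'=g$, their quotient satisfies \eqref{eqTh} with
$$
Q(y,z)=\frac{H(y,z)\,w'(z)}{a_0\,g(y)},\qquad f=\frac{\hat a}{a_0}+\frac{\hat a'}{a_0g}.
$$

\emph{Assertion i).} Put $j=z-y$ and $e(y,z)=|a(z)-a(y)|/a(y)$. By \eqref{harn},
$$
e(y,z)\le Cg(y)\big(\max(e^{2j},e^{-\kappa j})-1\big).
$$
For $j>0$ we also have $e(y,z)\le1$. We use the latter bound for the term $gk$ of $J$ when $j>0$, and the former in all other cases. Lemma \ref{lemk} ii) then gives $|J|\,e(y,z)\le Cg(y)(1+|j|^{-\nu})$. Hence
$$
\frac{|J(y,z)|\,n_t(z)\,|w(z)-w(y)|}{a_0\,g(y)}\le C(1+|j|^{-\nu})\,\frac{n(z)}{a_0}.
$$
By Fubini's theorem and the monotonicity of $W$, both integrals in i) are at most
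$$
C\int(1+|z-y|^{-\nu})\,\frac{n(z)}{a_0}\,W(z)\,\md z .
$$
This is bounded, by \eqref{comp}.

\emph{Assertion ii).} For $z>y$ we have $J(y,z)\ge k_0g(y)$. Also $w'\ge|A'|/a_0$ and $k_0n_t\,\md y=\kappa a_0^2A\,\md\mu$. Therefore
$$
Q(y,z)\ge\kappa\,|A'(z)|\int_{r>e^z}A\,\md\mu\qquad\text{for }z>y .
$$
Since $A\ge|A'|/\kappa$, the claim follows from Lemma \ref{lemcomp}.

\emph{Assertion iii).} The function $\hat n$ vanishes for $r\le r_1$, and $|\hat n|+|\hat n'|\le Cr^{-\kappa}$. By Lemma \ref{lemk} ii),
$$
\hat a\le C,\qquad|\hat a'|\le C\min(r^2,r^{-\kappa}).
$$
Since $a_t\ge0$ and $a\le Cr^{-\kappa}$, the function $a$ drops by a fixed amount on a fixed interval of $y$. So \eqref{harn} gives $|a'|\ge c\min(r^2,r^{-\kappa})$. By \eqref{comp}, we also have $|a'|\ge c\min(e^{2\xi},e^{-\kappa\xi})$. As $a_0g\ge|a'|$,
$$
\frac{|\hat a'|}{a_0g}\le C\min\big(1,\ \ell^2(1+e^{(\kappa+2)\xi})\big)\le C\ell^{2\delta/(\kappa+2)}W .
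$$
It remains to note that $\ell$ and $1/a_0$ decay exponentially in $\tau$, by \eqref{rates}.
\end{proof}

\begin{remark}
For $s>2$, the kernel $J(y,\cdot)$ still changes sign only once, which is enough for Theorem \ref{thm2}. In general it does so at a point $z_*\ne y$, and then the argument above does not give $Q\ge0$.
\end{remark}

\begin{lemma}\label{lemH}
Let $s\le2$. There are $\zeta\in\bR$ and $\eta_1>0$ such that $|\Theta-\zeta|\le Ce^{-\eta_1\tau}W$.
\end{lemma}

\begin{proof}
We also write $Q$ for the integral operator in \eqref{eqTh}. Since $D\xi\ge c$, Lemma \ref{lemkey} i) gives constants $c_2,C_2>0$ with
$$
(D-Q)W\ge2c_2W-C_2 .
$$
Choose $\xi_0$ so that $c_2W\ge2C_2$ for $\xi\ge\xi_0$. Let $q$ be as in Lemma \ref{lemkey} ii), valid for $\tau\ge\tau_0$.

We consider functions of two points $y_1,y_2$, and let $D$ be the derivative along pairs of particle paths. Let $S$ be the set where both points have $\xi\le\xi_0$. Let $Q_i$ be the jump operator in the variable $y_i$ with the nonnegative kernel
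$$
Q(y_i,z)-q\,I_S\,I_{\xi_0<\xi(z)<\xi_0+1},
$$
and put $\mathbf L=D-Q_1-Q_2+qI_S$. The function $\Xi=\Theta(y_1)-\Theta(y_2)$ satisfies
$$
\mathbf L\Xi=f(y_1)-f(y_2),
$$
because the two integrals of $\Theta$ over $\{\xi_0<\xi<\xi_0+1\}$ cancel.

Let $W_i=W(y_i)$, $\epsilon=q/(2C_2)$, and $V=1+\epsilon(W_1+W_2)$. The jumps that we removed increase $W$. Therefore
$$
\mathbf LV\ge\epsilon\big(2c_2(W_1+W_2)-2C_2\big)+qI_S\ge\epsilon c_2(W_1+W_2)\ge cV .
$$
By Lemma \ref{lemkey} iii), for small $\eta_1$ and large $N$, the function $E=\Xi-Ne^{-\eta_1\tau}V$ satisfies $\mathbf LE\le0$ for $\tau\ge\tau_0$, and $E\le0$ at $\tau_0$. It is bounded above on compact time intervals. Where $E>0$, we have $DE\le C\sup E_+$ by Lemma \ref{lemkey} i). Gronwall's inequality gives $E\le0$, and so
$$
|\Theta(y_1)-\Theta(y_2)|\le Ce^{-\eta_1\tau}(W_1+W_2).
$$

By \eqref{eqTh}, it follows that $|D\Theta|\le Ce^{-\eta_1\tau}$ for $\xi\le0$. On each unit interval of $\tau$, some particle stays in this region. Hence the value of $\Theta$ at $\xi=0$ varies by at most $Ce^{-\eta_1\tau}$ on $[\tau,\tau+1]$. It thus converges to some $\zeta$ at this rate, and the lemma is proved.
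\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
We integrate $(Z-\zeta w)'=(\Theta-\zeta)w'$ from $y=-\infty$ and multiply by $a$. Since $w$ and $W$ are increasing, Lemma \ref{lemH} gives
\begin{equation}\label{almost}
\chi P=\frac1d+\Big(\zeta-\frac1d\Big)(1-A)+O(e^{-\eta_1\tau}W).
\end{equation}
Next we integrate against $\mu$. We have $\int W\,\md\mu\le C$ and
$$
\int\chi P\,\md\mu=\frac{\int\chi n\,\md y}{\kappa\int n\,\md y}=\frac1\kappa+O(1/a_0).
$$
Thus $(\zeta-1/d)(1-\bar A)=s/(\kappa d)+O(e^{-c\tau})$. It follows that $\zeta>1/d$ and, by \eqref{rates},
\begin{equation}\label{lim}
\kappa\bar A=\frac{\kappa\zeta-1}{\zeta-1/d}+O(e^{-c\tau}),\qquad B=1+\frac1{d\zeta-1}+O(e^{-c\tau}).
\end{equation}

\emph{The region $\xi\le\epsilon\tau$.} Fix $\epsilon\in(0,1)$ with $\epsilon\delta<\eta_1$. For large $\tau$, we have $\chi=1$ in this region, and the error in \eqref{almost} is $O(e^{-c\tau})$. Let $\tilde M=M/(u(t,0)\ell^d)$. At fixed $\xi$, \eqref{almost} and \eqref{lim} give
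$$
\partial_\tau\log\tilde M=\frac{A-B+d(B-1)P}P=O(e^{-c\tau}).
$$
Hence $\tilde M$ converges to a positive limit, with relative error $O(e^{-c\tau})$ in this region. By \eqref{comp}, $n/a_0=(d/\omega_d)e^{-\kappa\xi}\tilde M$ converges exponentially in $L^1\cap L^\infty$ as a function of $\xi$. By \eqref{conv}, $A$ converges exponentially in $L^\infty$. Now \eqref{almost} shows that $P$ and $\tilde u=\tilde M/(\omega_de^{d\xi}P)$ also converge, with relative error $O(e^{-c\tau})$ for $\xi\le\epsilon\tau$.

The limit of $\tilde u$ is admissible and solves \eqref{prof}. By Theorem \ref{thm2}, it is a dilation of $U/U(0)$, and $\zeta$ is related to $\beta$ by \eqref{par}. Integrating \eqref{rates} with the help of \eqref{lim}, we get
$$
(T-t)a_0=b\Big(\zeta-\frac1d\Big)+O(e^{-c\tau}),\qquad\ell=\ell_*(T-t)^\beta\big(1+O(e^{-c\tau})\big)
$$
for some $\ell_*>0$. Choose $\lambda$ so that the core length of $u_*$ is exactly $\ell_*(T-t)^\beta$. By \eqref{par} and the definition of $\ell$, the central densities of $u$ and $u_*$ then match as well. Therefore
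\begin{equation}\label{inner}
u/u_*=1+O(e^{-c\tau})\qquad\text{for }\xi\le\epsilon\tau\text{ and large }\tau .
\end{equation}
Since $e^{-\tau}\le C(T-t)^c$, this is the required estimate.

\emph{The region $\xi>\epsilon\tau$.} Take a point of this region with $r$ small, and trace its particle back. By \eqref{freeze}, its radius is at most $Cr$ as long as it stays in the region. So it cannot stay there until $t=0$, and it meets $\xi=\epsilon\tau$ at a time $\tau_1$ at which $\ell\le Cr$. Since $B\le C$, we have $e^{-\tau_1}\le Cr^c$. By \eqref{tail}, $u_*r^\gamma=c_*+O(e^{-c\xi})$ for $\xi\ge0$. By \eqref{inner}, $ur^\gamma=c_*+O(e^{-c\tau_1})$ on the particle at time $\tau_1$, and by \eqref{freeze} this remains true afterwards. Thus $u/u_*=1+O(r^c)$.

Finally, where $T-t+|x|\ge c$, we have $u\le C(1+|x|)^{-d}\le Cu_*$. The theorem is proved.
\end{proof}

\section{An example}

We end by showing that Theorem \ref{thm4} does not extend to all $\alpha\in(2-d,2)$.

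\begin{example}\label{ex5}
Let $d$ be sufficiently large, $\alpha=2-d+\sqrt d$, and $u_0=e^{-|x|^2}$. Then there is no function $\lambda(t)>0$ such that $u(t,\lambda(t)x)/u(t,0)$ converges a.e.\ to an admissible function as $t\to T$.
\end{example}

Suppose there were such a limit. Lemma \ref{lemcomp} would give $\lambda\asymp\ell$. By dominated convergence, the ratio
$$
\mathcal R=(\text{median of }\mu)/\ell
$$
would then converge. We shall show that $\mathcal R$ oscillates. The reason is that $\mu$ stays at one scale for a long time and then jumps to a much smaller one.

Here $d=s^2$. Below, $o(1)$ refers to $s\to\infty$, all constants are absolute, and $L=\log s$.

\emph{The kernel.} By \eqref{euler}, $\psi(r)=\mathbb E(1-r^2\mathsf T)_+^{s/2-1}$ for a random variable $\mathsf T\in[0,1]$ with mean $\kappa/(d+2)$. Markov's inequality gives $\mathbb P(\mathsf T<1/2)\le3/s$. Thus $\psi\le1$ is nonincreasing,
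\begin{equation}\label{psi}
1-sr^2/2\le\psi(r)\le e^{-sr^2/5}+3/s,
\end{equation}
and $1-\psi(r)=(1+o(1))sr^2/2$ when $sr^2=o(1)$.

\emph{Lagrangian variables.} We use the time $\theta=\kappa\tau/s$ and label particles by their initial radius $\rho$. Let
$$
\Phi(\theta,\rho)=\rho^2/s+\int_0^\theta(1-A)\,\md\theta,
$$
with the integral taken along the particle path. This function increases in both variables. The radius $X$ of the particle and the measure $\mu$, regarded as a measure on labels, satisfy
\begin{equation}\label{lag}
1\le\frac{e^\tau X}\rho\le e^{s\Phi/\kappa},\qquad\md\mu=\cZ^{-1}e^{-s\Phi}\,\md(\rho^s),\qquad\ell=e^{-\tau}\cZ^{1/s},
\end{equation}
where $\cZ(\theta)$ is the normalizing constant. By \eqref{rep}, $\mu((0,\rho])$ is nondecreasing in time.

Call a time \emph{good} if the label $R$ at which $\Phi=1$ satisfies
$$
\mu((R,\infty))\le s^{-1/4},\qquad\Phi\le\sqrt s\,(\rho/R)^2\ \text{ for }\rho\le R .
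$$
The initial time is good, with $R=\sqrt s$, because $\rho^2$ then has mean and variance $s/2$.

Start from any good time. Shift $\theta$ and rescale the labels so that $\theta=0$ and $R=1$; then \eqref{lag} holds with $\tau$ shifted by a constant. At this time,
$$
e^{-s}\le\cZ\le2,\qquad\mu((0,\rho])\le(e\rho)^s,\qquad\mathcal R\le3 .
$$
It suffices to find $L/3\le\theta_1<\theta_2$ such that $\mathcal R\ge cs^{1/3}$ at $\theta_1$ and the time $\theta_2$ is good.

\emph{The slow stage.} Let $p(\theta)=\mu((0,1/4))$. Let $\theta_1$ be the first time at which $p=1/s$, or $L$ if that is earlier. For $\theta\le L$ and $\rho\le1$ we have $\Phi\le L+1$, so $e^\tau X=(1+o(1))\rho$. Until $\theta_1$, the interval $[1/4,1]$ carries all but $2s^{-1/4}$ of $\mu$. Put $z=\sqrt s\,\rho$. By \eqref{conv}, the properties of $\psi$, and the monotonicity of $A$,
\begin{align}
\Phi(\theta_1,\rho)&\ge\Phi(0,\rho)+\theta_1(1-e^{-z^2/6})-o(1)&&\text{for all }\rho,\label{Ph1}\\
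\Phi(\theta_1,\rho)&=(1+o(1))Gz^2+o(1)&&\text{for }z\le L^{-1/4},\label{Ph2}
\end{align}
where
$$
G=\frac12\int_0^{\theta_1}\!\!\int_{[1/4,1]}\rho^{-2}\,\md\mu\,\md\theta\in[\theta_1/3,\,8\theta_1].
$$

At time $\theta_1$, let $\Sigma=s^{-1}\log\cZ$ and $F=\log\rho-\Phi$, so that $\md\mu=se^{s(F-\Sigma)}\,\md\rho/\rho$. From $\partial_\theta\Phi\le1$, $p\le1/s$, and \eqref{Ph1}, we get
$$
-\theta_1-1\le\Sigma\le-\theta_1+o(1).
$$
Since $\Phi$ increases in $\rho$, we have $F\le\Sigma$. Taking $z=L^{-1/2}$ in \eqref{Ph2} gives
\begin{equation}\label{Sig}
\Sigma\ge-\tfrac12L-\tfrac12\log L-9 .
\end{equation}
Hence $\theta_1\le2L/3$ and $p(\theta_1)=1/s$.

For fixed $\epsilon>0$, the part of $(0,1/4)$ on which $F\le\Sigma-\epsilon$ has measure at most $e^{-\epsilon s/2}$, because $F\le\log\rho$ and $|\Sigma|\le L$. So the supremum of $F$ on $(0,1/4)$ is $\Sigma-o(1)$. We locate it by considering three ranges of $z$.

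If $z\ge L$ and $\rho<1/4$, then $F\le-\log4-\theta_1+o(1)\le\Sigma-1/3$ by \eqref{Ph1}. The supremum is therefore attained where $z\le L$. There $F\le\log L-L/2$, so $\theta_1\ge L/3$. In particular, by \eqref{lag},
$$
\mathcal R\ge e^{-\Sigma}/4\ge cs^{1/3}\qquad\text{at time }\theta_1 .
$$
If $L^{-1/4}\le z\le L$, then $F\le\log L-L/2-c\sqrt L\le\Sigma-1$ by \eqref{Ph1} and \eqref{Sig}. If $z\le L^{-1/4}$, we use \eqref{Ph2} and the fact that $\log z-Gz^2$ has a strict maximum at $Gz^2=1/2$. We conclude that
\begin{equation}\label{peak}
\mu\big((0,1/4)\setminus\mathcal N\big)\le e^{-cs},\qquad\mathcal N:=\{1/3\le Gz^2\le2/3\}.
\end{equation}

\emph{The fast stage.} Let $\theta_2=\theta_1+s^{-2/3}$. On $[\theta_1,\theta_2]$, $\Phi$ changes by at most $s^{-2/3}$. So \eqref{Ph2} and \eqref{peak} persist, with a smaller $c$. On $\mathcal N$ we have $z=o(1)$, and hence $A\ge(1-o(1))(1-p)$. On the other hand, $A\le1-\Pi+\psi(1)$ everywhere. Thus the $\mu$-average of $A$ over $[1/4,\infty)$ is at most $(1-p)/2+4/s$. By the identity in \eqref{rep},
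$$
\frac{\md p}{\md\theta}\ge\frac s3\,p\,(1-p)^2\qquad\text{as long as }1-p\ge\tfrac12s^{-1/4}.
$$
It follows that $1-p$ falls below $\frac12s^{-1/4}$ within time $Cs^{-3/4}$, and so before $\theta_2$.

\emph{The time $\theta_2$ is good.} Let $R_2$ be the label at which $\Phi(\theta_2,\cdot)=1$. By \eqref{Ph2}, it corresponds to $Gz^2=1+o(1)$. So it lies to the right of $\mathcal N$, and $R_2^{-2}\asymp sL$. By \eqref{peak}, $\mu((R_2,\infty))\le s^{-1/4}$ at time $\theta_2$.

For $\rho\le R_2$, \eqref{psi} and \eqref{lag} give
$$
\Phi(\theta_2,\rho)\le(\sqrt s+s\mathcal I)\rho^2,\qquad\mathcal I:=\int_0^{\theta_2}\!\!\int\rho^{-2}\,\md\mu\,\md\theta .
$$
The labels in $[1/4,\infty)$ contribute at most $16L$ to $\mathcal I$. Those in $[R_2/4,1/4)$ contribute at most
$$
16R_2^{-2}\int_0^{\theta_2}p\,\md\theta\le16R_2^{-2}\big(L/s+s^{-2/3}\big).
$$
Finally, $\mu((0,\rho])\le(e\rho/R_2)^s$ at time $\theta_2$, and hence at all earlier times. So the labels below $R_2/4$ contribute at most $CLR_2^{-2}(e/4)^s$. Altogether,
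$$
\Phi(\theta_2,\rho)\le Cs^{1/3}(\rho/R_2)^2\le\sqrt s\,(\rho/R_2)^2 .
$$
Thus $\theta_2$ is good. By induction, $\liminf_{t\to T}\mathcal R\le3$ and $\limsup_{t\to T}\mathcal R\ge cs^{1/3}$. This proves the claim of Example \ref{ex5}.

\end{document}
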